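\documentclass[a4paper,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{flushleft}
{\Large\bf Null controllability of one-dimensional parabolic equations\\[2mm]
with coefficients measurable in space and time}\\[6mm]
{\small\textbf{Abstract:}
We prove that a uniformly parabolic equation on an interval is null controllable, in any time and from any set of positive measure, when its coefficients are real, bounded and merely measurable in both variables. For a control region independent of time, the cost is at most $\exp(C(1+1/T+\|b\|_\infty+\|q\|_\infty^{1/2}))$, where $b$ is the drift and $q$ the potential. The exponent $\frac12$ is optimal and replaces the exponent $\frac23$ given by Carleman estimates. As a consequence, semilinear and quasilinear heat equations on an interval are globally null controllable in any time for nonlinearities of growth $|s|\log^p|s|$ with $p<2$. This is known to fail for $p>2$.

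The proof rests on a growth bound for oscillating solutions, which takes the place of a growth bound for the monodromy matrix.}
\end{flushleft}

\section{Introduction}

Let $T>0$, and let $a,b,q$ be real measurable functions on $Q:=(0,T)\times(0,1)$ with
\begin{equation}\label{coef}
 \lambda\le a\le\lambda^{-1}\quad\text{for some }\lambda\in(0,1],\qquad b,q\in L^\infty(Q).
\end{equation}
Given a measurable set $D\subseteq Q$, consider the problem
\begin{equation}\label{control}
 \begin{aligned}
 &\partial_ty-\partial_x(a\,\partial_xy)+\partial_x(by)-qy=g\mathbf 1_D,\\
 &y(t,0)=y(t,1)=0,\qquad y(0,\cdot)=y_0.
 \end{aligned}
\end{equation}
It is called \emph{null controllable} if for each $y_0\in L^2(0,1)$ some control $g$ produces $y(T,\cdot)=0$. The basic case is $D=(0,T)\times\omega$ with an interval $\omega$.

By duality, this is a property of the adjoint equation
\begin{equation}\label{adj}
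 Lu:=\partial_tu+\partial_x(a\,\partial_xu)+b\,\partial_xu+qu=0.
\end{equation}
One needs an \emph{observability inequality}, which bounds $u(0,\cdot)$ by a constant times a norm of $u|_D$ for all solutions with Dirichlet boundary conditions. The constant measures the cost of the control. We are concerned with two questions.
\begin{itemize}
\item[(1)] Does observability require any regularity of $a(t,x)$?
\item[(2)] How does the cost depend on the size of $q(t,x)$?
\end{itemize}

For regular coefficients, null controllability is due to H.O.~Fattorini and D.L.~Russell \cite{FR}, and in higher dimensions to G.~Lebeau and L.~Robbiano \cite{LR} and to A.V.~Fursikov and O.Yu.~Imanuvilov \cite{FI}. Coefficients $a(x)$ of bounded variation were treated in \cite{FZ3,LeR}. G.~Alessandrini and L.~Escauriaza \cite{AE} reached bounded measurable coefficients which do not depend on time, and \cite{MRR} admits certain degenerate and singular ones. These last two papers use eigenfunction expansions. Carleman estimates allow dependence on time, but they involve derivatives of $a$. Arbitrary sets $D$ of positive measure are known to be admissible for the heat equation \cite{AEWZ} and for analytic coefficients \cite{EMZ}. To our knowledge, null controllability under the sole assumption \eqref{coef} has remained open, even if $b=q=0$ and $\omega$ is an interval.

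Question (2) arises already for $a=1$. E.~Fern\'andez-Cara and E.~Zuazua \cite{FZ1} bounded the cost by $\exp(C(1+\frac1T+T\|q\|_\infty+\|q\|_\infty^{2/3}))$. In \cite{FZ2} they deduced global null controllability for nonlinearities of growth $|s|\log^p|s|$ with $p<\frac32$, and gave counterexamples for $p>2$. The range in between was left as an open problem; see also \cite[Chapter~7]{Co}. The exponent $\frac23$ is optimal for systems in even space dimensions \cite{DZZ}. In one dimension it was lowered to $\frac12$ for potentials independent of time \cite{ZZ}, but the potentials produced by linearisation do depend on time. K.~Le~Balc'h \cite{LB} reached $p<2$ under sign conditions and for large times.

Theorem~\ref{obs} answers both questions. No regularity is needed, $D$ may be any set of positive measure, and the correct exponent is $\frac12$. We derive it from a Remez-type inequality at a single time, Theorem~\ref{remez}. Theorem~\ref{nonlin} then settles the nonlinear problem in one dimension for all $p<2$, for arbitrarily short times and without sign conditions. The case $p=2$ is covered only when the leading constant of the nonlinearity is small.

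One step of the proof has a parallel in the work of R.~Pruckner, J.~Reiffenstein and H.~Woracek \cite{PRW} on the growth of Nevanlinna matrices, which refines a method of R.~Romanov \cite{Ro}. They write a monodromy matrix as a product, and normalise each factor by its own dilation, adapted to the local data and to the spectral parameter. When the coefficients depend on time there is no monodromy matrix. We show in Theorem~\ref{growth} that a similar scheme bounds the size of a solution with $m$ prescribed changes of sign, by a quantity exponential in $m$. The factors are multiplied by means of the determinant identity of S.~Karlin and J.~McGregor \cite{KM}.

If a solution $u$ is very small on $\omega$, adding a small multiple of this oscillating solution creates $m$ nodal domains. They cannot escape, because they cannot cross a curve on which $u$ is large. So many nodal domains force decay like $e^{-cm^2T}$, and this outweighs the exponential growth. This step is a quantitative use of Sturm's principle, cf.\ \cite{An}, and of the decay in thin domains familiar from the work of E.M.~Landis \cite{La}.

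\subsection*{Solutions and paths}

A \emph{Dirichlet solution} is a real function $u\in L^2(0,T;H^1_0)\cap H^1(0,T;H^{-1})$ with $Lu=0$. It lies in $C([0,T];L^2)$ and is determined by $u(T)$.

We say that the coefficients are \emph{smooth} if they are defined and $C^\infty$ on $\R^2$, all their derivatives are bounded, and \eqref{coef} holds on $\R^2$. In this case, a \emph{classical solution} on a rectangle $[0,t_*]\times[\alpha,\beta]$ is a continuous real function which is smooth and satisfies \eqref{adj} in the interior. A \emph{path} is a solution of
\[
 \mathrm dX_t=(\partial_xa+b)(t,X_t)\dd t+\sqrt{2a(t,X_t)}\dd B_t,
\]
where $B$ is a Brownian motion. For a path starting at time $0$ we set
\[
 W_t:=\exp\int_0^tq(s,X_s)\dd s,\qquad \Gamma:=e^{T\|q\|_\infty},
\]
so that $\Gamma^{-1}\le W_t\le\Gamma$ on $[0,T]$. Let $v$ be a classical solution, let $X_0\in(\alpha,\beta)$, and let $\tau$ be the minimum of $t_*$ and the exit time of $X$ from $(\alpha,\beta)$. By It\^o's formula,
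\begin{equation}\label{mart}
 W_{t\wedge\tau}\,v(t\wedge\tau,X_{t\wedge\tau})\quad\text{is a bounded continuous martingale.}
\end{equation}

\subsection*{Conventions}

We write $u(t)$ for $u(t,\cdot)$, $\|\cdot\|$ for the (essential) supremum norm, and $|\omega|$ for Lebesgue measure. The positive constants $p_0,C_1,C_2,c_2$ depend only on $\lambda$. In particular, they do not depend on derivatives of smooth coefficients. The classical facts that we use are stated in the appendix.

\section{An upper bound for oscillating solutions}

Our first task is to produce a solution which changes sign many times within a given set of points, and which is not too large elsewhere.

\begin{theorem}\label{growth}
Assume that the coefficients are smooth. Let $\varepsilon\in(0,1]$, let $m\ge\max\{\frac1T,\|b\|\}$ be an integer, and let $0=x_0<x_1<\dots<x_{2m}<1$ satisfy
\[
 x_i-x_{i-1}\ge\frac{\varepsilon}{2m},\qquad i=1,\dots,2m.
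\]
Then there exist points $y_1<\dots<y_m$ among $x_1,\dots,x_{2m}$ and a classical solution $w$ on $[0,T]\times[0,1]$ such that
\[
 w(\cdot,0)=0,\qquad w(0,y_k)=(-1)^k\quad(k=1,\dots,m),\qquad
 \|w\|\le\Gamma^4\Big(\frac e\varepsilon\Big)^{C_1m}.
\]
\end{theorem}

\noindent No condition is imposed on $w$ at $x=1$.

\begin{remark}
To see the connection with \cite{PRW}, let $a=a(x)$ and $b=q=0$. Then $e^{zt}\phi(x)$ solves \eqref{adj} if and only if
\[
 \binom{\phi}{a\phi'}'=\begin{pmatrix}0&1/a\\-z&0\end{pmatrix}\binom{\phi}{a\phi'}.
\]
After conjugation with $\operatorname{diag}(|z|^{1/4},|z|^{-1/4})$, the transfer matrix over an interval of length $r=|z|^{-1/2}$ is bounded by a constant. This conjugation is the effect of the change of variables $(t,x)\mapsto(t/r^2,x/r)$, which remains available when the coefficients depend on time. As in \cite{PRW}, we let the dilation vary from one factor to the next. Using one value of $r$ throughout would give $e^{Cm/\varepsilon}$ in place of $(e/\varepsilon)^{Cm}$.
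\end{remark}

\subsection{Proof of Theorem \ref{growth}}

The first lemma treats a single factor. It is a standard consequence of Harnack's inequality.

\begin{lemma}\label{cell}
There exists $p_0\in(0,1)$ with the following property. Assume that the coefficients are smooth, and let $s,z\in\R$ and $r>0$ with $r\|b\|\le1$. Let $J\subseteq[z-3r,z+3r]$ be an interval of length $r$. Then a path starting at time $s$ from a point of $[z-3r,z+3r]$ satisfies
\[
 \PP\big(|X_t-z|<4r\text{ for all }t\in[s,s+r^2],\ X_{s+r^2}\in J\big)\ge p_0.
\]
\end{lemma}

\begin{proof}
The dilation $(t,x)\mapsto((t-s)/r^2,(x-z)/r)$ preserves the bounds for $a$ and multiplies $b$ by $r$. Hence we may assume that $s=z=0$, $r=1$ and $\|b\|\le1$. Paths do not depend on $q$, so we may also take $q=0$.

Let $y$ be the midpoint of $J$ and $J':=[y-\frac14,y+\frac14]$. Choose a continuous function $\chi$ with $\mathbf 1_{J'}\le\chi\le\mathbf 1_J$. Let $\psi\ge0$ be the classical solution on $[0,1]\times[-4,4]$ with $\psi(1)=\chi$ and $\psi(\cdot,\pm4)=0$. By \eqref{mart}, the probability in question is at least $\psi(0,X_0)$.

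Setting $\psi:=1$ on $[1,2]\times J'$ gives a classical solution on $[0,2]\times J'$. We apply Theorem~\ref{harnack} on this rectangle and then on $[0,1]\times[-4,4]$. This yields
\[
 1=\psi(\tfrac32,y)\le C\psi(\tfrac12,y)\le C^2\psi(0,X_0)
\]
with $C>1$ depending only on $\lambda$.
\end{proof}

\noindent
Multiplying such factors will give a lower bound $\beta^{2m}$ for a determinant of size $2m$. Inverting the whole matrix could then cost $\beta^{-2m}$. The next lemma shows that the cost drops to about $\beta^{-2}$ if only half of the values are prescribed.

\begin{lemma}\label{matrix}
Let $H$ be a $2m\times2m$ matrix with nonnegative entries and row sums at most $\Gamma$. Assume that $\det H\ge\beta^{2m}$ with $\beta>0$. Then there exist indices $i_1<\dots<i_m$ and $\xi\in\R^{2m}$ with
\[
 (H\xi)_{i_k}=(-1)^k\quad(k=1,\dots,m),\qquad \max_j|\xi_j|\le2m^2\Gamma\beta^{-2}.
\]
\end{lemma}

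\begin{proof}
Let $\sigma_1\ge\dots\ge\sigma_{2m}$ be the singular values of $H$. The Hilbert--Schmidt norm gives $\sigma_1\le\sqrt{2m}\,\Gamma$. Since $\det H\le\sigma_1^m\sigma_m^m$, we obtain $\sigma_m\ge\beta^2/(\sqrt{2m}\,\Gamma)$.

Let $U$ be the $2m\times m$ matrix whose columns are the first $m$ left singular vectors. Every $\zeta$ in its range equals $H\xi$ for some $\xi$ with $|\xi|\le|\zeta|/\sigma_m$, in Euclidean norms. Choose rows $i_1<\dots<i_m$ of $U$ for which the corresponding square submatrix $U_0$ maximises $|\det U_0|$. By Cramer's rule, all entries of $UU_0^{-1}$ have modulus at most $1$. Thus $\zeta:=UU_0^{-1}\big((-1)^k\big)_{k=1}^m$ satisfies $\zeta_{i_k}=(-1)^k$ and $|\zeta|\le m\sqrt{2m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
\emph{Step 1: the dilations.} Set $n:=2m$ and $\theta:=\frac1{8n}$. For $k\ge0$ and $i=1,\dots,n$ define
\[
 r_k:=\varepsilon\theta(1+\theta)^k,\qquad t_k:=\sum_{j<k}r_j^2,\qquad z_{i,k}:=x_i+8(n+i)(r_k-r_0).
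\]
Let $K$ be the least integer with $r_K\ge3\theta$. Then
\begin{equation}\label{K}
 r_K\le4\theta=\frac1{4m},\qquad K\le1+32m\log\frac3\varepsilon,\qquad t_K\le\frac{r_K^2}{2\theta}\le\frac1{2m}<T.
\end{equation}
In particular, $r_k\|b\|\le1$ for $k\le K$. Since $8r_0=\frac\varepsilon n$, we have
\begin{equation}\label{fan}
 \begin{aligned}
 &z_{1,k}\ge8r_k,&\quad& z_{i+1,k}-z_{i,k}\ge8r_k,\\
 &0\le z_{i,k+1}-z_{i,k}\le2r_k,&& 2\le z_{i,K}\le9.
 \end{aligned}
\end{equation}
Let $X^1,\dots,X^n$ be independent paths with $X^i_0=x_i$, and let $W^i$ be their weights. Let $A_i$ be the event that, for every $k=0,\dots,K-1$,
\[
 |X^i_t-z_{i,k}|<4r_k\ \text{ on }[t_k,t_{k+1}]\qquad\text{and}\qquad |X^i_{t_{k+1}}-z_{i,k+1}|\le\frac{r_k}2.
\]
By \eqref{fan}, Lemma~\ref{cell} applies at each step. The Markov property gives
\begin{equation}\label{tube}
 \PP(A_i)\ge p_0^K.
\end{equation}
Let $\sigma$ be the first time at which the inequalities $0<X^1_t<\dots<X^n_t<10$ fail. By \eqref{K} and \eqref{fan}, we have $\sigma>t_K$ on $A_1\cap\dots\cap A_n$.

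\medskip\noindent\emph{Step 2: the determinant.}
For $j=1,\dots,n$ choose a continuous function $\chi_j\colon\R\to[0,1]$ which equals $1$ for $|x-z_{j,K}|\le\frac12r_K$ and vanishes for $|x-z_{j,K}|\ge r_K$. The supports are disjoint, arranged in increasing order, and contained in $(1,10)$. Let $w_j$ be the classical solution on $[0,t_K]\times[0,10]$ with $w_j(t_K)=\chi_j$ which vanishes for $x=0$ and $x=10$. By \eqref{mart},
\begin{equation}\label{rows}
 w_j\ge0,\qquad w_1+\dots+w_n\le\Gamma.
\end{equation}
Set $H:=(w_j(0,x_i))_{i,j=1}^n$. We bound $\det H$ from below by the argument of Karlin and McGregor, in martingale form. With $\tau_i$ as in \eqref{mart}, let
\[
 Z_{ij}(t):=W^i_{t\wedge\tau_i}\,w_j(t\wedge\tau_i,X^i_{t\wedge\tau_i}).
\]
The rows of $Z$ are independent bounded continuous martingales. Therefore $\det Z$ is a bounded continuous martingale, and it starts at $\det H$.

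If $\sigma\le t_K$, then $Z(\sigma)$ has a zero row or two proportional rows, so $\det Z(\sigma)=0$. If $\sigma>t_K$, the points $X^i_{t_K}$ are in increasing order, so only the identity permutation can contribute to $\det Z(t_K)$. Optional stopping and \eqref{tube} now yield
\[
 \det H=\EE\Big[\mathbf 1_{\{\sigma>t_K\}}\prod_{i=1}^nW^i_{t_K}\chi_i(X^i_{t_K})\Big]
 \ge\Gamma^{-n}\,\PP(A_1\cap\dots\cap A_n)\ge\Big(\frac{p_0^K}\Gamma\Big)^n.
\]

\medskip\noindent\emph{Step 3: the solution.}
Apply Lemma~\ref{matrix} with $\beta:=p_0^K/\Gamma$, and set $y_k:=x_{i_k}$. For $x\in[0,1]$ define
\[
 w(t,x):=\sum_{j=1}^n\xi_jw_j(t,x)\quad(t\le t_K),\qquad w(t,x):=0\quad(t_K<t\le T).
\]
All $\chi_j$ vanish on $[0,1]$. Hence $w$ is continuous, and it is a classical solution by Theorem~\ref{classical}. It vanishes for $x=0$ and has the required values at the points $(0,y_k)$. By \eqref{rows},
\[
 \|w\|\le\Gamma\max_j|\xi_j|\le2m^2\,\Gamma^4p_0^{-2K}.
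\]
The bound for $K$ in \eqref{K} finishes the proof.
\end{proof}

\section{Propagation of smallness at a fixed time}

We return to coefficients which satisfy only \eqref{coef}.

\begin{theorem}\label{remez}
Let $u$ be a Dirichlet solution with $u(T)\in L^\infty(0,1)$, and let $\omega\subseteq(0,1)$ be measurable with $|\omega|>0$. Then, for every integer $m\ge8(1+\frac1T+\|b\|)$,
\begin{equation}\label{remezeq}
 \|u(0)\|\le e^{7T\|q\|}\Big(\frac e{|\omega|}\Big)^{C_2m}
 \Big(\int_\omega|u(0,x)|\dd x+e^{-c_2m^2T}\|u(T)\|\Big).
\end{equation}
\end{theorem}

\begin{remark}
The factor $(e/|\omega|)^{C_2m}$ has the same form as in the Remez inequality for polynomials of degree $m$, and comes from Theorem~\ref{growth}. The factor $e^{-c_2m^2T}$ is the decay forced by $m$ nodal domains. Letting $m\to\infty$ shows that $u(0)$ cannot vanish on a set of positive measure unless $u(0)=0$.
\end{remark}

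\subsection{Proof of Theorem \ref{remez}}

We express the decay in terms of paths. This avoids any discussion of the shape of nodal domains.

\begin{lemma}\label{collide}
Assume that the coefficients are smooth, and let $m\ge8(1+\frac1T+\|b\|)$. Then independent paths $X^1,\dots,X^m$, starting at time $0$ from arbitrary points, satisfy
\[
 \PP\big(0<X^1_t<\dots<X^m_t<1\text{ for all }t\in[0,T]\big)\le e^{-c_2m^3T},\qquad c_2:=\frac{p_0^2}{512}.
\]
\end{lemma}

\begin{proof}
Set $r:=\frac8m$. Then $r\|b\|\le1$ and $r^2\le T$. Condition on the paths up to a time $s$, and assume that $0<X^1_s<\dots<X^m_s<1$. Among the $\lfloor\frac m2\rfloor$ pairs $(X^{2k-1}_s,X^{2k}_s)$, at most $\frac m8$ have distance greater than $r$. So at least $\frac m4$ of them have distance at most $r$.

For such a pair apply Lemma~\ref{cell} to both paths, with $z:=X^{2k}_s$. With probability at least $p_0^2$ we have
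\[
 X^{2k}_{s+r^2}\in[z,z+r],\qquad X^{2k-1}_{s+r^2}\in[z+2r,z+3r],
\]
and then the order is reversed. Different pairs move independently. Hence the conditional probability that the order persists until time $s+r^2$ is at most $(1-p_0^2)^{m/4}\le e^{-p_0^2m/4}$. The interval $[0,T]$ contains $\lfloor T/r^2\rfloor\ge Tm^2/128$ consecutive steps of length $r^2$, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{remez}]
\emph{Step 1: reduction to smooth data.}
Extend $a$ by $1$ and $b,q$ by $0$ to $\R^2$, and mollify. This preserves \eqref{coef} and does not increase $\|b\|$ or $\|q\|$. Approximate $u(T)$ in $L^2$ by functions from $C_c^\infty(0,1)$ bounded by $\|u(T)\|$. By Theorem~\ref{weak}, the corresponding solutions converge to $u$ in $C([0,T];L^2)$, and \eqref{remezeq} passes to the limit. We may thus assume that the coefficients are smooth and that $u$ is a classical solution vanishing for $x=0$ and $x=1$.

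Set $A:=\|u(0)\|$, and let $S$ be the maximum of $|u|$ on $[0,T]\times[0,1]$. Then $A\le S\le\Gamma\|u(T)\|$. We may assume that $A>0$ and, changing the sign of $u$ if necessary, that $A=u(0,x_*)$ with $x_*\in(0,1)$.

\medskip\noindent\emph{Step 2: a curve on which $u$ is large.}
Consider the martingale \eqref{mart} for $u$ and a path from $x_*$. It starts at $A$. If it reached $\frac A2$ almost surely, optional stopping would give $A=\frac A2$. So there is a trajectory along which it stays above $\frac A2$. This trajectory does not reach $0$ or $1$ up to time $T$, because $u$ vanishes there. We obtain a continuous function $\gamma\colon[0,T]\to(0,1)$ with
\begin{equation}\label{barrier}
 \gamma(0)=x_*,\qquad u(t,\gamma(t))>\frac A{2\Gamma}\quad\text{for }t\in[0,T].
\end{equation}
From now on $\gamma$ is a fixed curve.

\medskip\noindent\emph{Step 3: adding an oscillating solution.}
Set
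\[
 \delta:=\frac2{|\omega|}\int_\omega|u(0,x)|\dd x.
\]
By Chebyshev's inequality, $\{x\in\omega: |u(0,x)|\le\delta\}$ has measure at least $\frac12|\omega|$. After the reflection $x\mapsto1-x$, if necessary, its part $\omega'$ in $(0,x_*)$ has measure at least $\frac14|\omega|$. Divide $(0,x_*)$ into $4m$ consecutive intervals which meet $\omega'$ in sets of equal measure. Pick a point of $\omega'$ from each interval with even number. These $2m$ points satisfy the hypothesis of Theorem~\ref{growth} with $\varepsilon:=\frac18|\omega|$.

Let $y_1<\dots<y_m<x_*$ and $w$ be given by that theorem, and set
\[
 G:=\Gamma^4\Big(\frac{8e}{|\omega|}\Big)^{C_1m},\qquad \eta:=\frac A{2\Gamma G},\qquad v:=u+(-1)^{m+1}\eta w.
\]
Then $|v|\le2S$ and $v(\cdot,0)=0$. By \eqref{barrier}, $v$ is positive along $\gamma$.

If $\delta>\frac\eta2$, then
\begin{equation}\label{alt1}
 A\le\frac{8\Gamma G}{|\omega|}\int_\omega|u(0,x)|\dd x.
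\end{equation}
Assume from now on that $\delta\le\frac\eta2$. With $s_k:=(-1)^{m+1+k}$ we then have $s_kv(0,y_k)\ge\frac\eta2$ for $k=1,\dots,m$. Note that $s_m=-1$.

\medskip\noindent\emph{Step 4: the sign changes are trapped.}
Let $X^1,\dots,X^m$ be independent paths with $X^k_0=y_k$. Let $\tau_k$ be the minimum of $T$ and the exit time of $X^k$ from $(0,1)$, and consider the independent events
\[
 E_k:=\big\{s_kv(t,X^k_t)>0\text{ for all }t\in[0,\tau_k]\big\}.
\]
Stopping the martingale \eqref{mart} for $s_kv$ at its first zero gives
\begin{equation}\label{Ek}
 \frac\eta2\le s_kv(0,y_k)\le2\Gamma S\,\PP(E_k).
\end{equation}
Suppose that all $E_k$ occur. On $[0,\tau_m]$ the function $v$ is negative along $X^m$, so this path meets neither $0$ nor $\gamma$. As $y_m<x_*$, it stays strictly between them, and therefore $\tau_m=T$. Next, $v$ is positive along $X^{m-1}$ on $[0,\tau_{m-1}]$. So $X^{m-1}$ stays strictly between $0$ and $X^m$, and $\tau_{m-1}=T$. Continuing in this way, we find
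\[
 0<X^1_t<\dots<X^m_t<\gamma(t)<1\qquad\text{for all }t\in[0,T].
\]
By \eqref{Ek} and Lemma~\ref{collide},
\[
 \Big(\frac\eta{4\Gamma S}\Big)^m\le\PP(E_1\cap\dots\cap E_m)\le e^{-c_2m^3T}.
\]
Taking the $m$-th root, we arrive at
\begin{equation}\label{alt2}
 A=2\Gamma G\eta\le8\Gamma^3G\,e^{-c_2m^2T}\|u(T)\|.
\end{equation}
Thus one of \eqref{alt1} and \eqref{alt2} holds. Each of them implies \eqref{remezeq} with a suitable constant $C_2$.
\end{proof}

\section{Observability and null controllability}

The following theorem is our main result.

\begin{theorem}\label{obs}
Assume \eqref{coef}, and let $D\subseteq Q$ be measurable with $|D|>0$. Then every Dirichlet solution satisfies
\begin{equation}\label{obseq}
 \|u(0)\|\le\mathcal K\iint_D|u|\dd x\dd t,
\end{equation}
where $\mathcal K$ can be chosen as follows.
\begin{itemize}
\item[\rm(i)] If $D=(0,T)\times\omega$, then
\[
 \mathcal K=\exp\Big(C\Big(1+\frac1T+\|b\|+\|q\|^{\frac12}\Big)\Big)
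\]
with $C$ depending only on $\lambda$ and $|\omega|$.
\item[\rm(ii)] In general,
\[
 \mathcal K=\exp\Big(C\big(1+\|b\|+\|q\|^{\frac12}\big)+T\|q\|\Big)
\]
with $C$ depending only on $\lambda$, $T$ and $D$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{null}
In the situation of Theorem~\ref{obs}, for every $y_0\in L^2(0,1)$ there exists $g\in L^\infty(D)$ with $\|g\|\le\mathcal K\|y_0\|_{L^1}$ such that the solution of \eqref{control} satisfies $y(T)=0$.
\end{corollary}

\begin{proof}
The restrictions $u|_D$ of Dirichlet solutions form a subspace of $L^1(D)$. By \eqref{obseq}, the functional $u|_D\mapsto-\int_0^1y_0\,u(0)\dd x$ is well defined there and has norm at most $\mathcal K\|y_0\|_{L^1}$. By the Hahn--Banach theorem, it is represented by some $g\in L^\infty(D)$ obeying the same bound. Testing \eqref{control} with $u$ gives
\[
 \int_0^1y(T)u(T)\dd x=\int_0^1y_0\,u(0)\dd x+\iint_Dgu\dd x\dd t=0.
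\]
Since $u(T)\in L^2(0,1)$ is arbitrary, $y(T)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{obs}}

The last term in \eqref{remezeq} is removed by the telescoping method of L.~Miller \cite{Mi2} and of K.D.~Phung and G.~Wang \cite{PW}. Write $D_t:=\{x:(t,x)\in D\}$ and $\mu:=1+\|b\|+\|q\|^{1/2}$.

\begin{lemma}\label{tele}
Let $\nu\in(0,1]$ and $E:=\{t\in(0,T):|D_t|\ge\nu\}$. Assume that $0<h\le t_*\le T$, that $h\mu\le1$, and that
\begin{equation}\label{dens}
 \big|E\cap[t_*-s,t_*]\big|\ge\tfrac34s\qquad\text{for }0<s\le h.
\end{equation}
Then every Dirichlet solution with bounded $u(T)$ satisfies
\[
 \|u(t_*-h)\|\le e^{C/h}\iint_D|u|\dd x\dd t,
\]
where $C$ depends only on $\lambda$ and $\nu$.
\end{lemma}

\begin{proof}
Set $I:=\iint_D|u|$, $h_k:=2^{-k}h$ and $t_k:=t_*-h_k$. Moreover, let
\[
 M:=1+2C_2\log\frac e\nu,\qquad N:=\max\Big\{40,\frac{32M}{c_2}\Big\}.
\]
By \eqref{dens}, the set $E\cap[t_k,t_{k+1}]$ has measure at least $\frac14h_k$. It therefore contains a point $t$ with $\int_{D_t}|u(t,x)|\dd x\le4I/h_k$.

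The interval $[t,t_{k+2}]$ has length between $\frac14h_k$ and $h_k$. Both $1+\|b\|$ and $h_k\|q\|$ are at most $1/h_k$. Hence Theorem~\ref{remez} applies on this interval, with $\omega:=D_t$ and $m:=\lceil N/h_k\rceil\le2N/h_k$. The maximum principle gives $\|u(t_k)\|\le e^{1/h_k}\|u(t)\|$. Together,
\begin{align*}
 \|u(t_k)\|&\le e^{8/h_k}\Big(\frac e\nu\Big)^{2C_2N/h_k}\Big(\frac{4I}{h_k}+e^{-c_2N^2/(4h_k)}\|u(t_{k+2})\|\Big)\\
 &\le e^{MN/h_k}\Big(I+e^{-8MN/h_k}\|u(t_{k+2})\|\Big).
\end{align*}
Since $h_{k+2}=\frac14h_k$, the numbers $F_k:=e^{-2MN/h_k}\|u(t_k)\|$ satisfy
\[
 F_k-F_{k+2}\le e^{-MN/h_k}I.
\]
They tend to $0$ because $u$ is bounded. Summation over even $k$ gives $F_0\le I$, which is the assertion with $C=2MN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obs}]
By Theorem~\ref{weak} and density, it suffices to consider bounded $u(T)$.

For (i), apply Lemma~\ref{tele} with $\nu:=|\omega|$ and $t_*=h:=\min\{T,\frac1\mu\}$.

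For (ii), let $\nu:=|D|/(2T)$. By Fubini's theorem, $E$ has positive measure. Let $t_*\in(0,T)$ be a density point of $E$, and choose $h_D\in(0,t_*]$ such that \eqref{dens} holds for $s\le h_D$. Apply Lemma~\ref{tele} with $h:=\min\{h_D,\frac1\mu\}$, and use that $\|u(0)\|\le e^{T\|q\|}\|u(t_*-h)\|$.
\end{proof}

\section{Sharpness and an application}

\subsection{The size of the cost}

The term $\frac1T$ in Theorem~\ref{obs}\,(i) is needed already for the heat equation, whenever $\omega$ is an open set which is not dense \cite{Mi1}. The usual tunnelling example shows that the exponent of $\|q\|$ cannot be lowered.

\begin{example}
Let $T=1$, $a=1$, $b=0$ and $\omega=(0,\frac14)$. For large $k$ set $q:=-k^2\mathbf 1_{(0,1/2)}$. The first Dirichlet eigenvalue $\rho$ of $-\partial_x^2-q$ lies in $(0,4\pi^2]$, as one sees from test functions supported in $[\frac12,1]$. The eigenfunction $\phi$ can be normalised so that
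\[
 \phi(x)=\sinh\big(x\sqrt{k^2-\rho}\,\big)\qquad\text{for }x\in[0,\tfrac12].
\]
The function $e^{\rho t}\phi(x)$ is a Dirichlet solution. Hence every admissible constant in \eqref{obseq} satisfies
\[
 \mathcal K\ge e^{-\rho}\,\frac{\phi(\frac12)}{\phi(\frac14)}\ge\exp\Big(\tfrac14\sqrt{\|q\|-4\pi^2}-4\pi^2\Big).
\]
\end{example}

\subsection{Nonlinear equations}

Consider the problem
\begin{equation}\label{quasi}
 \begin{aligned}
 &\partial_ty-\partial_x\big(\alpha(t,x,y)\,\partial_xy\big)+f(y)=g\mathbf 1_{(0,T)\times\omega},\\
 &y(t,0)=y(t,1)=0,\qquad y(0)=y_0.
 \end{aligned}
\end{equation}
Here $\alpha(t,x,s)$ is measurable in $(t,x)$ and continuous in $s$, with $\lambda\le\alpha\le\lambda^{-1}$. The function $f\colon\R\to\R$ is locally Lipschitz with $f(0)=0$.

\begin{theorem}\label{nonlin}
Let $\omega\subseteq(0,1)$ be measurable with $|\omega|>0$. There exists $\varepsilon_0>0$, depending only on $\lambda$ and $|\omega|$, with the following property. If
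\begin{equation}\label{f}
 \limsup_{|s|\to\infty}\frac{|f(s)|}{|s|\log^2|s|}<\varepsilon_0^2,
\end{equation}
then for every $T>0$ and $y_0\in L^\infty(0,1)$ there exist a bounded control $g$ and a bounded weak solution $y$ of \eqref{quasi} with $y(T)=0$.
\end{theorem}

\noindent
This covers $f(s)=\pm s\log^p(1+|s|)$ and $f(s)=\pm|s|\log^p(1+|s|)$ for $0<p<2$. In the other direction, \cite{FZ2} gives for each $p>2$ a function $f$ of growth $|s|\log^p|s|$ for which null controllability fails, with $\alpha=1$ and $\omega$ a proper subinterval. So the threshold $2$ is sharp. The fixed point argument below, including the use of a short control time, follows \cite{FZ2}.

\begin{proof}
Let $C$ be the constant from Theorem~\ref{obs}\,(i), and set $\varepsilon_0:=1/(6C+2)$. By \eqref{f} we can choose $R$ so large that $\kappa:=\varepsilon_0\log R$ satisfies
\[
 \kappa\ge\max\Big\{1,\frac1T\Big\},\qquad |f(s)|\le\kappa^2|s|\ \text{ for }|s|\le R,\qquad 2\|y_0\|\le R^{\frac12}.
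\]
It suffices to reach zero at time $T':=1/\kappa$, since $y$ and $g$ can then be extended by zero. For $n\ge1$ put $q_n(s):=-sf(s)/(s^2+\frac1n)$. These functions are continuous. On $[-R,R]$ we have $|q_n|\le\kappa^2$, and $sq_n(s)\to-f(s)$ uniformly.

Fix $n$, and let $\mathcal B$ be the set of all $z\in L^2((0,T')\times(0,1))$ with $|z|\le R$. For $z\in\mathcal B$ consider \eqref{control} on $(0,T')$ with
\[
 a:=\alpha(t,x,z(t,x)),\qquad b:=0,\qquad q:=q_n(z(t,x)),\qquad D:=(0,T')\times\omega.
\]
Let $\Phi(z)$ be the set of its solutions $y$ which satisfy $y(T')=0$ and belong to a control with $\|g\|\le e^{3C\kappa}\|y_0\|$. This set is convex, and it is nonempty by Corollary~\ref{null}. By the maximum principle, each $y\in\Phi(z)$ satisfies
\[
 \|y\|\le e^{\kappa^2T'}\big(\|y_0\|+T'\|g\|\big)\le2e^{(3C+1)\kappa}\|y_0\|=2R^{\frac12}\|y_0\|\le R.
\]
So $\Phi(z)\subseteq\mathcal B$. By the energy estimate, all these solutions lie in a bounded subset of $L^2(0,T';H^1_0)\cap H^1(0,T';H^{-1})$ which does not depend on $z$ or $n$. That subset is relatively compact in $L^2$ by the Aubin--Lions lemma.

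The graph of $\Phi$ is closed. Indeed, let $z_j\to z$ and $y_j\to y$ in $L^2$, where $y_j\in\Phi(z_j)$. Along a subsequence, the coefficients converge boundedly almost everywhere, the controls converge weakly-$*$, and $y_j$ converges weakly in the above space. Hence the equation, the bound for the control and the values at $t=0$ and $t=T'$ pass to the limit.

Theorem~\ref{fixed} provides $y^{(n)}\in\Phi(y^{(n)})$. This function solves \eqref{quasi} with $-sq_n(s)$ in place of $f(s)$, and vanishes at time $T'$. All bounds are uniform in $n$. The same compactness argument therefore yields a subsequence which converges to the required solution.
\end{proof}

\appendix
\section{Classical facts}

The first statement is the basic theory of weak solutions; see \cite[Chapter~III]{LSU}.

\begin{theorem}\label{weak}
Assume \eqref{coef}.
\begin{itemize}
\item[\rm(i)] For each final value $u(T)\in L^2(0,1)$ there is a unique Dirichlet solution. For $y_0\in L^2(0,1)$ and $g\in L^2(D)$, problem \eqref{control} has a unique solution in $L^2(0,T;H^1_0)\cap H^1(0,T;H^{-1})$. In both cases the norm of the solution in this space is bounded in terms of $\lambda$, $\|b\|$, $\|q\|$, $T$ and the $L^2$-norms of the data.
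\item[\rm(ii)] We have $\|u(s)\|\le e^{(t-s)\|q\|}\|u(t)\|$ for $s\le t$. If $b=0$, then $\|y\|\le e^{T\|q\|}(\|y_0\|+T\|g\|)$.
\item[\rm(iii)] Let $a_n,b_n,q_n$ satisfy \eqref{coef} uniformly and converge almost everywhere to $a,b,q$. If $u_n$ are Dirichlet solutions for these coefficients and $u_n(T)\to u(T)$ in $L^2$, then $u_n\to u$ in $C([0,T];L^2)$.
\end{itemize}
\end{theorem}

\noindent
Item (iii) is the energy estimate for $u_n-u$. With $L_n$ the operator belonging to $a_n,b_n,q_n$, we have $L_n(u_n-u)=(L-L_n)u$, and this tends to zero in $L^2(0,T;H^{-1})$ by dominated convergence.

For smooth coefficients we refer to \cite[Chapters~III and IV]{LSU}. The properties of paths, including \eqref{mart}, can be found in \cite[Chapters~5 and 6]{Fr}.

\begin{theorem}\label{classical}
Assume that the coefficients are smooth. Continuous data on the sides $t=t_*$, $x=\alpha$ and $x=\beta$ of $[0,t_*]\times[\alpha,\beta]$ are attained by a unique classical solution. A Dirichlet solution with $u(T)\in C_c^\infty(0,1)$ is classical. Distributional solutions of \eqref{adj} are smooth. In particular, a continuous function which is a classical solution on both sides of a line $t=\mathrm{const}$ is a classical solution.
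\end{theorem}

\noindent
Harnack's inequality is due to J.~Moser \cite{Mo}; for lower order terms see \cite{AS}. We state it for the direction of time in \eqref{adj}.

\begin{theorem}\label{harnack}
Assume that the coefficients are smooth, $\|b\|\le1$ and $q=0$. Let $\psi\ge0$ be a classical solution on $[0,t_*]\times[\alpha,\beta]$, let $0\le s<t<t_*$, and let $d>0$. Then
\[
 \psi(t,y)\le C\,\psi(s,x)\qquad\text{for }x,y\in[\alpha+d,\beta-d],
\]
where $C$ depends only on $\lambda$, $s$, $t$, $t_*$, $\beta-\alpha$ and $d$.
\end{theorem}

\noindent
Finally, we use Kakutani's fixed point theorem in the form given in \cite{BK}.

\begin{theorem}\label{fixed}
Let $\mathcal B$ be a nonempty closed convex subset of a Banach space. Let $\Phi$ assign to each $z\in\mathcal B$ a nonempty convex subset of $\mathcal B$. If $\Phi$ has closed graph and $\bigcup_z\Phi(z)$ is relatively compact, then $z\in\Phi(z)$ for some $z\in\mathcal B$.
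\end{theorem}

\end{document}
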